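\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\bf R}}
\newcommand{\E}{\mathcal E}
\newcommand{\nf}{\nabla_{\!f}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\osc}{osc}

\title[Continuity for infinitely degenerate equations]{Continuity of weak solutions to infinitely degenerate elliptic equations with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider equations in divergence form on $\R^m\times\R^k$ whose measurable coefficient matrix is comparable to $\diag(I_m,f(|x|)^2I_k)$, where $f$ is nondecreasing and may vanish to infinite order at the origin. We characterize the functions $f$ for which all weak solutions are continuous. If $m=1$, in particular in the plane, no condition on $f$ is needed. If $m\ge2$, continuity is equivalent to the divergence of a family of integrals. We also show that, in every dimension $n\ge3$ and for every $\sigma>0$, there is a bounded discontinuous solution with a matrix comparable to $\diag(I_{n-1},e^{-2|x_1|^{-\sigma}})$. Thus the Kusuoka--Stroock theorem has no counterpart for measurable coefficients.
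\end{abstract}

\maketitle

{\small
{\it MSC: 35B65, 35J70, 35H10, 35D30.}
{\it Keywords:} continuity; De Giorgi method; expansion of positivity; infinitely degenerate equation; measurable coefficients; nondoubling geometry.
}

\section{Introduction}

This paper is concerned with the continuity of weak solutions to
\begin{equation}\label{eq}
\dv(A(x,y)\nabla u)=0,\qquad A(x,y)\simeq\begin{pmatrix}I_m&0\\0&f(|x|)^2I_k\end{pmatrix},
\end{equation}
where $(x,y)\in\R^m\times\R^k$, the matrix $A$ is merely measurable, and $f:(0,\infty)\to(0,\infty)$ is nondecreasing. We determine for which $f$ the continuity theorem of De Giorgi and Nash remains true. The answer is expressed through
\begin{equation}\label{homega}
h(t)=\int_0^tf(s)\,ds,\qquad \omega(t)=\frac{h(t)}{tf(t)}\in(0,1].
\end{equation}
If $m=1$, every weak solution is continuous, whatever $f$ is. Its oscillation in the box $\{|x|<r,\ |y|<h(r)\}$ decays like $r^\alpha$, with $\alpha>0$ independent of $f$; see Theorem~\ref{plane}. If $m\ge2$, the weak solutions of all equations \eqref{eq} are continuous if and only if
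\begin{equation}\label{crit}
\int_0^1\omega(t)^\beta\,\frac{dt}{t}=\infty\qquad\text{for every }\beta>0;
\end{equation}
see Theorem~\ref{main}. When \eqref{crit} fails, discontinuous solutions exist also if $f(|x|)$ is replaced by $f(|x_1|)$; see Theorem~\ref{counter}.

The theory for smooth coefficients is classical. Fedi\u{\i}~\cite{Fed} proved that $\partial_x^2+f(x)^2\partial_y^2$ is hypoelliptic for every smooth $f$ vanishing only at the origin. Kusuoka and Stroock~\cite{KS} found that $\partial_{x_1}^2+\partial_{x_2}^2+f(|x_1|)^2\partial_y^2$, with a smooth monotone weight, is hypoelliptic exactly when $t\log f(t)\to0$ as $t\to0$. For $f(t)=e^{-t^{-\sigma}}$ this means $\sigma<1$. Measurable coefficients arise from quasilinear equations, for which continuity is the starting point of the higher regularity theory; see Rios--Sawyer--Wheeden~\cite{RSW}.

For measurable coefficients and degeneracies of finite order, H\"older continuity goes back to Franchi and Lanconelli~\cite{FL}; see also Sawyer--Wheeden~\cite{SW}. Their arguments use the doubling property of Lebesgue measure on the balls of the control metric. This property is lost when $f$ vanishes to infinite order, and so is the usual Sobolev inequality, by Korobenko--Maldonado--Rios~\cite{KMR}. Such weights are also outside the theory based on integrability of the ellipticity ratio, for which we refer to Guerra~\cite{Gue} and the references therein.

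The work closest to ours is the memoir of Korobenko, Rios, Sawyer and Shen~\cite{KRSS}; see also Korobenko--Sawyer~\cite{KoSa}. It treats matrices comparable to $\diag(I_{n-1},f(|x_1|)^2)$ by means of Orlicz--Sobolev inequalities. Local boundedness is proved there for $f(t)=e^{-t^{-\sigma}}$ with $\sigma<1$, which is sharp when $n\ge3$. Continuity is obtained only for degeneracies no stronger than
\[
f(t)=t^{(\log\log\log(1/t))^\sigma},\qquad 0<\sigma<1.
\]
To our knowledge it has remained open, even in the plane, whether solutions are continuous in the range where they are known to be bounded, for instance for a single one of the weights $e^{-t^{-\sigma}}$. Our results show that the answer is positive for every $\sigma>0$ when $n=2$, and negative for every $\sigma>0$ when $n\ge3$. For the weight $f(|x_1|)$ with $n\ge3$ we prove that \eqref{crit} is necessary, but we do not decide whether it is sufficient.

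Our proof of continuity resembles in outline the method by which Kinnunen, Marola, Miranda and Paronetto~\cite{KMMP}, following DiBenedetto~\cite{DiB}, proved the parabolic Harnack inequality in metric spaces. That method combines a De Giorgi-type lemma, which turns integral information into a pointwise bound, with an expansion of positivity, and it needs only energy estimates. In \cite{KMMP} both steps rest on the doubling property. We avoid this property in two ways. The De Giorgi iteration is carried out with the measure $f^2\,dx\,dy$ and with cutoff functions of $y$ alone, and then its constants are uniform in $f$. Positivity is expanded only to a thin shell on which the equation is uniformly elliptic, and we keep track of the loss. The quantity $\log h$ plays the part of time. In one unit of this time the oscillation is reduced by a power of $\omega$, and the power is exactly one when $m=1$. We also use Moser's logarithmic estimate~\cite{Mos} and the level set argument of Boccardo--Gallou\"et~\cite{BG}.

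The material is arranged in the following way. Section~\ref{prel} contains the choice of scales and a weighted Sobolev inequality. Weak solutions are defined in Section~\ref{sol}, and their local boundedness is shown in Section~\ref{bdd}. Section~\ref{cont} is devoted to continuity, and Section~\ref{disc} to the construction of discontinuous solutions.

\section{Preliminaries}\label{prel}

Throughout, $m,k\ge1$, $n=m+k$, and $f:(0,\infty)\to(0,\infty)$ is nondecreasing. As a function on $\R^n$, $f$ stands for $f(|x|)$. The function $h$ in \eqref{homega} is convex and strictly increasing. Suprema, infima and oscillations are essential ones. We write
\[
\nf u=(\nabla_xu,\,f\nabla_yu),\qquad d\nu=f^2\,dx\,dy,\qquad Q_r=\{|x|<r,\ |y-y_0|<h(r)\},
\]
where $y_0\in\R^k$ is a given point.

For a bounded open set $\Omega$, let $H_f(\Omega)$ be the Hilbert space of all $u\in L^2(\Omega)$ whose distributional derivatives $\nabla_xu$ and $f\nabla_yu=\nabla_y(fu)$ are in $L^2(\Omega)$. Mollification in $y$ commutes with $\nf$ and produces functions that are locally in $H^1$. Hence smooth functions are locally dense, and the rules for products, compositions and truncations hold as in $H^1$. The closure of $C_c^\infty(\Omega)$ is denoted by $H_{f,0}(\Omega)$. It contains every $\varphi\in H_f(\Omega)$ that has compact support, or that satisfies $0\le\varphi\le\psi$ with $\psi\in H_{f,0}(\Omega)$. By the Poincar\'e inequality in the variable $x_1$, $\|\nf\varphi\|_2$ is an equivalent norm on $H_{f,0}(\Omega)$.

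We now choose the scales. Given $R>0$, define $t_0=R>t_1>\cdots$ by $h_j:=h(t_j)=2^{-j}h(R)$, and put
\[
\delta_j=t_j-t_{j+1},\qquad w_j=\frac{\delta_j}{t_j},\qquad a_j=\frac{h_{j+1}}{\delta_j}.
\]
The number $a_j$ is the mean value of $f$ on $[t_{j+1},t_j]$. Since $f$ is monotone,
\begin{equation}\label{basic}
f\le a_j\ \text{on }(0,t_{j+1}],\qquad f\ge a_j\ \text{on }[t_j,\infty),\qquad \delta_{j+1}\ge\tfrac12\delta_j,\qquad w_j\le\tfrac12 .
\end{equation}

\begin{definition}
An index $j$ is \emph{good} if $\delta_{j+i}\le2^{i+2}\delta_j$ for all $i\ge1$.
\end{definition}

\begin{lemma}\label{good}
\begin{enumerate}
\item[(a)] For $p\ge1$ and $0\le j_0\le j_1$,
\[
\sum_{j_0\le j\le j_1,\ j\text{ good}}w_j^p\ge\frac34\sum_{j_0\le j\le j_1}w_j^p-1 .
\]
\item[(b)] $\sum_{j<N}w_j\ge\frac12\log(R/t_N)$. In particular there are infinitely many good indices.
\item[(c)] If \eqref{crit} holds, then $\sum_{j\text{ good}}w_j^p=\infty$ for every $p>1$.
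\end{enumerate}
\end{lemma}

\begin{proof}
If $j$ is not good, then $w_j<2^{-i-2}w_{j+i}$ for some $i\ge1$, because $t_{j+i}<t_j$. Thus $w_j^p\le\sum_{i\ge1}2^{-i-2}w_{j+i}^p$. If $S=\sum_{j_0\le j\le j_1}w_j^p$, the indices that are not good contribute at most $\sum_{i\ge1}2^{-i-2}(S+i)\le S/4+1$ to $S$. This proves (a). Part (b) follows from $\log(t_j/t_{j+1})=-\log(1-w_j)\le2w_j$.

On $[t_{j+1},t_j]$ we have $\omega\le h_j/(t_{j+1}a_{j+1})=4w_{j+1}$. Hence
\[
\int_{t_{j+1}}^{t_j}\omega^{p-1}\frac{dt}t\le2w_j(4w_{j+1})^{p-1}\le2\cdot4^{p-1}(w_j^p+w_{j+1}^p),
\]
and (c) follows from (a).
\end{proof}

At a good scale the weight can be brought to a normal form. We say that $f$ is \emph{normalized at} $T\ge32$ if
\begin{equation}\label{norm}
f\ge1\ \text{ on }[T-4,T+4],\qquad f(r)\le\frac{b}{(1+|T-r|)^2}\ \text{ for }0<r\le T+4,
\end{equation}
where $b\ge1$ is the absolute constant given by the next lemma. For a normalized weight we use the cylinders and shells
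\[
Z(\rho,K)=\{|x|<\rho,\ |y|<K\},\qquad \Sigma(K)=\{T-2<|x|<T+2,\ |y|<K\}.
\]

\begin{lemma}\label{rescale}
Let $j$ be good, and put $\ell_x=\delta_j/64$, $\ell_y=\ell_xa_{j+3}$ and $T=t_{j+2}/\ell_x$. Then
\[
32\le T\le64/w_j,\qquad \ell_x(T+4)\le t_{j+1},\qquad 2^{-15}h_j\le\ell_y\le2^{-7}h_j,
\]
and $\tilde f(r)=f(\ell_xr)/a_{j+3}$ is normalized at $T$.
\end{lemma}

\begin{proof}
We have $t_j/4\le t_{j+2}\le t_j$ and $w_j\le1/2$, which gives the bounds for $T$. From $\delta_{j+3}\le32\delta_j$ we get $a_j/256\le a_{j+3}\le a_j$, which gives the bounds for $\ell_y$. By \eqref{basic}, $4\ell_x\le\min\{\delta_{j+1},\delta_{j+2}\}$. Therefore $\ell_x(T+4)\le t_{j+1}$, $\tilde f\ge1$ on $[T-4,T+4]$, and $\tilde f\le256$ on $(0,T+4]$.

Let $0<s<t_j$, and choose $i\ge0$ with $t_{j+i+1}<t_j-s/2\le t_{j+i}$. Then $s/2\le\delta_j+\dots+\delta_{j+i}\le2^{i+3}\delta_j$, and so
\[
f(t_j-s)\le\frac2s\,h(t_j-s/2)\le\frac2s\,2^{-i}h_j\le\frac{32\,\delta_jh_j}{s^2}=\frac{64\,a_j\delta_j^2}{s^2}.
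\]
For $r<T$ we take $s=t_j-\ell_xr\ge\ell_x(T-r)$ and obtain $\tilde f(r)\le2^{26}(T-r)^{-2}$.
\end{proof}

The following inequality replaces the Sobolev inequality. Its constant depends neither on $T$ nor on how fast $f$ vanishes.

\begin{lemma}\label{sob}
There are $q=q(n)>2$, with $k(\frac12-\frac1q)\le\frac12$, and $C=C(n)$ with the following property. If $f$ is normalized at $T$, $K>0$ and $\psi\in H_{f,0}(Z(T+4,K))$, then
\[
\|\psi\|_{L^2(\nu)}+\|\psi\|_{L^q(\nu)}\le C\|\nf\psi\|_2 .
\]
\end{lemma}

\begin{proof}
We may assume that $\psi$ is smooth, compactly supported and extended by zero, and that $\|\nf\psi\|_2=1$. For $0<\lambda<b$ let $r_\lambda=\inf\{r>0:f(r)>\lambda\}$ and $G_\lambda=\{|x|>r_\lambda\}\times\R^k$. By \eqref{norm}, $T+4-r_\lambda\le5(b/\lambda)^{1/2}$. We integrate along rays from the sphere $|x|=T+4$, and use that the radial density $r^{m-1}$ is nondecreasing, to obtain
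\[
\int_{G_\lambda}\psi^2\le C\lambda^{-1}.
\]
Moreover, $\|\nabla\psi\|_{L^2(G_\lambda)}\le b/\lambda$. Each point of $G_\lambda$ lies on the boundary of a half-space contained in $G_\lambda$, so these sets satisfy a cone condition with a fixed cone. The Sobolev embedding \cite[Theorem 4.12]{AF} gives $\|\psi\|_{L^{q_0}(G_\lambda)}\le C\lambda^{-1}$ for $q_0=2n/(n-1)\le4$.

Set $q=\frac32+\frac{q_0}4$. Then $k(\frac12-\frac1q)\le k(\frac12-\frac1{q_0})<\frac12$. By H\"older's inequality,
\[
\int_{G_\lambda}|\psi|^q\le\Big(\int_{G_\lambda}\psi^2\Big)^{3/4}\Big(\int_{G_\lambda}|\psi|^{q_0}\Big)^{1/4}\le C\lambda^{-7/4}.
\]
Since $\int|\psi|^s\,d\nu\le\int_0^b2\lambda\int_{G_\lambda}|\psi|^s\,dx\,dy\,d\lambda$ for $s=2$ and $s=q$, the claim follows.
\end{proof}

Two elementary facts complete this section. The second one is \cite[Lemma 7.1]{Giu}.

\begin{lemma}\label{matrix}
Let $\xi,F\in\R^n$, $\xi\ne0$, satisfy $F\cdot\xi\ge\varepsilon(|\xi|^2+|F|^2)$ with $\varepsilon>0$. Then the symmetric matrix
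\[
M=I-\frac{\xi\otimes\xi}{|\xi|^2}+\frac{F\otimes F}{F\cdot\xi}
\]
satisfies $M\xi=F$, and its eigenvalues lie between two positive constants depending only on $\varepsilon$.
\end{lemma}

\begin{proof}
By homogeneity let $|\xi|=1$, so that $\varepsilon\le F\cdot\xi\le|F|\le1/\varepsilon$. If $\zeta=a\xi+\zeta'$ with $\zeta'\perp\xi$, then $M\zeta\cdot\zeta=|\zeta'|^2+(F\cdot\zeta)^2/(F\cdot\xi)$ and $\varepsilon|a|\le|F\cdot\zeta|+|\zeta'|/\varepsilon$.
\end{proof}

\begin{lemma}\label{iter}
Suppose that $Y_i\ge0$ and $Y_{i+1}\le CB^iY_i^{1+\kappa}$, with $C,\kappa>0$ and $B>1$. If $Y_0\le C^{-1/\kappa}B^{-1/\kappa^2}$, then $Y_i\to0$.
\end{lemma}

\section{Weak solutions and energy estimates}\label{sol}

Let $M$ be a measurable $n\times n$ matrix field, not necessarily symmetric, such that
\begin{equation}\label{ell}
M\xi\cdot\xi\ge|\xi|^2,\qquad|M\xi|\le\Lambda|\xi|\qquad\text{for all }\xi\in\R^n,
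\end{equation}
and write $\E(u,\varphi)=\int M\nf u\cdot\nf\varphi\,dx\,dy$. Up to a constant factor, the symmetric matrices $A$ in \eqref{eq} are those of the form $DMD$, with $D=\diag(I_m,fI_k)$ and $M$ symmetric. Until the end of Section~\ref{cont}, the constants $c$ and $C$ depend only on $n$ and $\Lambda$.

\begin{definition}
A function $u$ that is locally in $H_f$ is a \emph{solution} in $\Omega$ if $\E(u,\varphi)=0$ for all $\varphi\in C_c^\infty(\Omega)$. It is a \emph{subsolution} if $\E(u,\varphi)\le0$ for all nonnegative $\varphi\in C_c^\infty(\Omega)$, and a \emph{supersolution} if $-u$ is a subsolution.
\end{definition}

\begin{remark}
Our continuity results also cover the quasilinear equations $\int\mathcal A(x,y,u,\nf u)\cdot\nf\varphi=0$ with $\mathcal A\cdot\xi\ge|\xi|^2$ and $|\mathcal A|\le\Lambda|\xi|$. By Lemma~\ref{matrix}, each solution of such an equation solves a linear one.
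\end{remark}

In the notation of Lemma~\ref{rescale}, if $u$ is a solution for the weight $f$, then $u(\ell_xx,y_0+\ell_yy)$ is a solution for the weight $\tilde f$, with the same $\Lambda$.

We need two energy estimates. Let $\eta\ge0$ be a Lipschitz function. If $\psi$ is a subsolution, $l\in\R$, and $\eta(\psi-l)_+$ has compact support, the test function $\eta^2(\psi-l)_+$ gives
\begin{equation}\label{cacc}
\int|\nf(\eta(\psi-l)_+)|^2\le C\int(\psi-l)_+^2|\nf\eta|^2 .
\end{equation}
If $v\ge0$ is a supersolution, $\lambda>0$, $L=\log(v+\lambda)$, and $\eta$ has compact support, the test function $\eta^2/(v+\lambda)$ gives
\begin{equation}\label{log}
\int\eta^2|\nf L|^2\le2\Lambda\int\eta\,|\nf L|\,|\nf\eta| .
\end{equation}

Away from $\{x=0\}$ the equation is locally uniformly elliptic. There solutions are continuous, and nonnegative solutions satisfy Harnack's inequality \cite[Theorems 8.20 and 8.22]{GT}. If $f$ is normalized at $T$, the ellipticity constants in $\{T-4<|x|<T+4\}$ depend only on $\Lambda$. A chain of balls of unit size then shows that, for $K\ge1$, $|x_0|=T$ and every nonnegative solution $v$ in $Z(T+4,8K)$,
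\begin{equation}\label{harn}
\sup_Uv\le e^{CK}\inf_Uv,\qquad U=\{|x-x_0|<2,\ |y|<2K\}.
\end{equation}

\section{Weak solutions and local boundedness}\label{bdd}

The next result carries a bound from the shell to the whole cylinder inside it, including the region where the equation degenerates.

\begin{prop}\label{dg}
There are $\varepsilon_0>0$ and $K_0\ge3$, depending only on $n$ and $\Lambda$, with the following property. Let $f$ be normalized at $T$, let $K\ge2$, and let $\psi$ be a subsolution in $Z(T+2,K)$ with $\psi\le0$ in $\Sigma(K)$. Assume that either
\begin{enumerate}
\item[(a)] $\int_{Z(T,2)}\psi_+^2\,d\nu\le\varepsilon_0$, or
\item[(b)] $\psi\le1$ and $K\ge K_0(1+(m-1)\log T)$.
\end{enumerate}
Then $\psi\le\frac12$ in $Z(T,1)$.
\end{prop}

\begin{proof}
For $l\ge0$ the function $(\psi-l)_+$ vanishes when $|x|>T-2$. We may therefore use \eqref{cacc} with a function $\eta=\eta(y)$ compactly supported in $\{|y|<K\}$. Together with Lemma~\ref{sob} this gives
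\begin{equation}\label{rh}
\|\eta(\psi-l)_+\|_{L^s(\nu)}^2\le C\int(\psi-l)_+^2|\nabla_y\eta|^2\,d\nu,\qquad s\in\{2,q\}.
\end{equation}

Assume (a). Put $l_i=\frac12(1-2^{-i})$, $\rho_i=1+2^{-i}$ and $Y_i=\int_{Z(T,\rho_i)}(\psi-l_i)_+^2\,d\nu$. Chebyshev's inequality gives $\nu(\{\psi>l_{i+1}\}\cap Z(T,\rho_i))\le4^{i+2}Y_i$. By H\"older's inequality and \eqref{rh} with $s=q$,
\[
Y_{i+1}\le C4^iY_i\,(4^{i+2}Y_i)^{1-2/q}.
\]
If $\varepsilon_0$ is small, Lemma~\ref{iter} yields $Y_i\to0$. Since $f>0$ almost everywhere, the claim follows.

Assume (b), and let $Y(\rho)=\int_{Z(T,\rho)}\psi_+^2\,d\nu$. By \eqref{rh} with $s=2$, there is $\ell=\ell(n,\Lambda)\ge1$ such that $Y(\rho)\le e^{-1}Y(\rho+\ell)$ whenever $\rho+\ell\le K$. From \eqref{norm} we get $Y(K)\le\nu(Z(T,K))\le CT^{m-1}K^k$. Hence
\[
Y(2)\le Ce^{-K/\ell}T^{m-1}K^k\le Ce^{-K/(2\ell)}T^{m-1}.
\]
For $K_0$ large this is at most $\varepsilon_0$, and (a) applies.
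\end{proof}

\begin{theorem}\label{bounded}
For all $m$, $k$ and $f$, every solution is locally bounded.
\end{theorem}

\begin{proof}
Only points $(0,y_0)\in\Omega$ need attention. Choose $R$ with $\overline{Q_R}\subset\Omega$ and a good index $j$, and rescale as in Lemma~\ref{rescale}. We obtain a solution $u$ in $Z(T+4,8)$, which is bounded in $\Sigma(2)$ by the classical theory. For a large constant $B$, Proposition~\ref{dg}(a) applies to $(u-\sup_{\Sigma(2)}u)/B$. Hence $u$ is bounded from above in $Z(T,1)$. The same argument applies to $-u$.
\end{proof}

\section{Weak solutions and continuity}\label{cont}

It remains to expand positivity to the shell. We begin with $m=1$. In this case the shell has two components $\Sigma^\pm(K)$, on which $\pm x>0$, and it is essential that the loss is no worse than $1/T$.

\begin{prop}\label{exp1}
Let $m=1$. There are $K_1\ge K_0$ and $c>0$, depending only on $n$ and $\Lambda$, with the following property. Let $f$ be normalized at $T$, and let $v\ge0$ be a solution in $Z(T+4,8K_1)$ such that $v\ge1$ on at least half of $Z(T/8,K_1)$, in the sense of Lebesgue measure. Then $v\ge c/T$ in $\Sigma(K_1)$.
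\end{prop}

\begin{proof}
We write $K$ for $K_1$, which is fixed in Step 3. Until then the constants do not depend on $K\ge1$. Put $D=Z(T+3,4K)$ and $\Phi=K^k/T$.

{\it Step 1.} We construct a supersolution below $v$ whose flux is of order $\Phi$. Take Lipschitz functions $0\le\eta_1,\eta_2\le1$ such that
\begin{itemize}
\item $\eta_1=1$ in $Z(T/8,K)$ and $\eta_1=0$ outside $Z(T/4,2K)$;
\item $\eta_2=1$ in $Z(T/4,2K)$ and $\eta_2=0$ outside $Z(T/2,3K)$.
\end{itemize}
Since $f\le4b/T^2$ for $|x|\le T/2$, we can arrange that $|\nf\eta_i|\le C/T$, and then $\|\nf\eta_i\|_2^2\le C\Phi$. Let $\vartheta=\eta_1\min\{v,1\}=\eta_1-\eta_1(1-v)_+$. By \eqref{cacc}, $\|\nf\vartheta\|_2^2\le C\Phi$.

The form $\E$ is bounded and coercive on $H_{f,0}(D)$. By the Lions--Stampacchia theorem \cite[Chapter II, Theorem 2.1]{KiSt} there is $\psi\in H_{f,0}(D)$, $\psi\ge\vartheta$, such that
\begin{equation}\label{vi}
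\E(\psi,\varphi-\psi)\ge0\qquad\text{for all }\varphi\in H_{f,0}(D)\text{ with }\varphi\ge\vartheta .
\end{equation}
In particular $\psi$ is a nonnegative supersolution in $D$. The choice $\varphi=\vartheta$ gives $\|\nf\psi\|_2^2\le C\Phi$. The choice $\varphi=\min\{\psi,v\}$ gives $\E(\psi-v,(\psi-v)_+)\le0$, so that $\psi\le v$. Finally, for $\mu>0$ the function $\varphi=(\psi-\mu)_++\mu\eta_2$ is admissible, and $\varphi-\psi=\mu\eta_2-\min\{\psi,\mu\}$. Hence
\begin{equation}\label{level}
\int_{\{\psi\le\mu\}}|\nf\psi|^2\le\mu\,\E(\psi,\eta_2)\le C\mu\Phi .
\end{equation}

{\it Step 2.} We show that
\begin{equation}\label{bg}
\int_Df\,|\nf\psi|\le CK^{1/2}\Phi .
\end{equation}
Lemma~\ref{sob}, applied to $\min\{\psi,\mu\}$, and \eqref{level} give $\nu(\{\psi>\mu\})\le C(\Phi/\mu)^{q/2}$. Also $\nu(D)\le CK^k$. Let $\mu_i=2^i\mu_0$ with $\mu_0=\Phi K^{-2k/q}$. We apply the Cauchy--Schwarz inequality on $\{\psi\le\mu_0\}$ and on each of the sets $\{\mu_i<\psi\le\mu_{i+1}\}$. Since $q>2$,
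\[
\int_Df\,|\nf\psi|\le C(K^k\mu_0\Phi)^{1/2}+C\sum_{i\ge0}\Big(\frac\Phi{\mu_i}\Big)^{q/4}(\mu_i\Phi)^{1/2}\le CK^{k(\frac12-\frac1q)}\Phi,
\]
and \eqref{bg} follows.

{\it Step 3.} Let $\mu=\sup_{\Sigma^+(2K)}v$ and $0<\lambda<1/2$, and suppose that $\mu\le\lambda$. Let $\zeta(x)$ be equal to $1$ on $[-T/8,T]$, equal to $0$ outside $(-T/4,T+1)$, and linear on the two remaining intervals. Let $\chi(y)=\min\{1,(2-|y|/K)_+\}$. We apply \eqref{log} to $L=\log(\psi+\lambda)$ with $\eta=\zeta\chi$.

The right-hand side has three parts. The part containing $\zeta'$ on $(-T/4,-T/8)$ is at most half of the left-hand side plus $C\Phi$, by Young's inequality. In the other two parts we use $|\nf L|\le\lambda^{-1}|\nf\psi|$. The part containing $\nabla_y\chi$ is estimated by \eqref{bg}. On $(T,T+1)\times\{|y|<2K\}$ we have $\psi\le\mu$, so that the remaining part is estimated by \eqref{level} and the Cauchy--Schwarz inequality. Altogether,
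\[
\int\zeta^2\chi^2|\nf L|^2\le C\Phi+\frac{C\Phi}{\lambda K^{1/2}}+\frac C\lambda K^{k/2}(\mu\Phi)^{1/2}.
\]

For at least half of the points $y$ with $|y|<K$, we have $\psi(\cdot,y)\ge1$ on a subset of $(-T/8,T/8)$ of positive measure. For almost every such $y$ the function $L(\cdot,y)$ is absolutely continuous. It is nonnegative at a point of $(-T/8,T/8)$, and at most $\log(2\lambda)$ at $x=T$. Thus $\int_{-T/8}^T|\partial_xL|^2\,dx\ge\log^2(2\lambda)/(2T)$. We conclude that, for some $C_1=C_1(n,\Lambda)$,
\[
\Phi\log^2(2\lambda)\le C_1\Big(\Phi+\frac{\Phi}{\lambda K^{1/2}}+\frac1\lambda K^{k/2}(\mu\Phi)^{1/2}\Big).
\]
Fix $\lambda$ with $\log^2(2\lambda)\ge3C_1$, and then $K=\max\{K_0,\lambda^{-2}\}$. We obtain
\[
\mu\ge\lambda^2\Phi K^{-k}=\lambda^2/T .
\]
This bound is also true if $\mu>\lambda$. By \eqref{harn}, $v\ge c/T$ in $\Sigma^+(K)$. The reflection $x\mapsto-x$ gives the same bound in $\Sigma^-(K)$.
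\end{proof}

For $m\ge2$ a polynomial loss is enough. We obtain it by passing through the interior of the cylinder along a chain of growing balls.

\begin{prop}\label{exp2}
Let $f$ be normalized at $T$, let $K\ge1$, and let $v\ge0$ be a solution in $Z(T+4,8K)$. Then
\[
\sup_{\Sigma(K)}v\le e^{C(K+\log T)}\inf_{\Sigma(K)}v .
\]
\end{prop}

\begin{proof}
Let $\lambda>0$ and $L=\log(v+\lambda)$, and let $g(x)$ be the mean value of $L(x,\cdot)$ over $\{|y|<1\}$. Fix a unit vector $e\in\R^m$. For $0\le s\le T$ consider the ball $B_s\subset\R^m$ with center $(T-s)e$ and radius $r_s=(1+s)/4$. In the doubled ball we have $|x|<T+1$ and $1+|T-|x||\ge(1+s)/2$, and hence $f\le C/r_s$.

There is therefore a function $\eta$, equal to $1$ on $B_s\times\{|y|<1\}$ and vanishing outside $2B_s\times\{|y|<2\}$, with $|\nf\eta|\le C/r_s$. From \eqref{log} we get $\int_{B_s}|\nabla g|^2\,dx\le Cr_s^{m-2}$. By the Poincar\'e inequality, the mean oscillation of $g$ over $B_s$ is at most $C$.

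If $1+s\le1+s'\le\frac98(1+s)$, then $B_s\cap B_{s'}$ contains a ball of radius $r_s/2$. Thus the mean values $g_{B_s}$ and $g_{B_{s'}}$ differ by at most $C$. After at most $C\log T$ such steps we find that $|g_{B_0}-g_{B_T}|\le C\log T$.

The ball $B_T$ does not depend on $e$. By \eqref{harn}, $|L-g_{B_0}|\le CK$ in $\{|x-Te|<2,\ |y|<2K\}$. As $e$ varies, these sets cover $\Sigma(K)$. Hence $\osc_{\Sigma(K)}L\le C(K+\log T)$, and we let $\lambda\to0$.
\end{proof}

\begin{prop}\label{step}
There are $c\in(0,1)$, $\beta\ge1$ and $K_*\ge1$, depending only on $n$ and $\Lambda$, with $\beta=1$ if $m=1$, such that the following holds. Let $u$ be a bounded solution in $Q_R$, and put $o_j=\osc_{Q_{t_j}}u$. Let $J_j$ be the least integer with
\[
2^{J_j}\ge K_*\big(1+(m-1)\log(64/w_j)\big).
\]
If $j$ is good and $j\ge J_j$, then
\begin{equation}\label{decay}
o_{j+15}\le(1-cw_j^\beta)\,o_{j-J_j}.
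\end{equation}
\end{prop}

\begin{proof}
Take $K_*=K_1$ if $m=1$ and $K_*=K_0$ if $m\ge2$, and let
\[
K=K_*(1+(m-1)\log(64/w_j)).
\]
We rescale as in Lemma~\ref{rescale}. Then $Z(T+4,8K)$ corresponds to a subset of $Q_{t_{j-J_j}}$, and $Z(T,1)$ to a set containing $Q_{t_{j+15}}$. We may assume that $u$ has infimum $0$ and supremum $2$ in $Q_{t_{j-J_j}}$.

Let $v$ be one of the functions $u$ and $2-u$. If $m=1$, we choose it so that $v\ge1$ on at least half of $Z(T/8,K)$. If $m\ge2$, we choose it so that $\sup_{\Sigma(K)}v\ge1$. Since $T\le64/w_j$, Proposition~\ref{exp1} or Proposition~\ref{exp2} gives
\[
v\ge\kappa:=cw_j^\beta\qquad\text{in }\Sigma(K).
\]
Proposition~\ref{dg}(b), applied to $\psi=1-v/\kappa$, shows that $v\ge\kappa/2$ in $Z(T,1)$. This proves \eqref{decay}, with a smaller $c$.
\end{proof}

We can now prove the two continuity theorems. A solution is continuous away from $\{x=0\}$ and locally bounded. It therefore has a continuous representative as soon as $\osc_{Q_r}u\to0$ as $r\to0$, for every $(0,y_0)\in\Omega$.

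\begin{theorem}[Continuity for $m=1$]\label{plane}
Let $m=1$, and let $f$ be any positive nondecreasing function. Then every solution is continuous. There are $C,\alpha>0$, depending only on $n$ and $\Lambda$, such that
\[
\osc_{Q_r}u\le C\Big(\frac rR\Big)^\alpha\osc_{Q_R}u,\qquad0<r\le R,
\]
for every bounded solution $u$ in $Q_R$.
\end{theorem}

\begin{proof}
Here $J_j=J$ does not depend on $j$. Choose $N$ with $t_{N+1}<r\le t_N$, so that $t_N\le2r$. Let $S$ be the sum of $w_j$ over the good indices $j$ with $J\le j\le N-15$. By Lemma~\ref{good}, $S\ge\frac38\log(R/t_N)-C$.

One of the residue classes modulo $J+15$ contributes at least $S/(J+15)$ to this sum. Along this class the estimates \eqref{decay} can be multiplied, because $o_j$ is nonincreasing. We obtain $o_N\le e^{-cS/(J+15)}o_0$, which is the claim.
\end{proof}

\begin{theorem}\label{suff}
If $m\ge2$ and \eqref{crit} holds, then every solution is continuous.
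\end{theorem}

\begin{proof}
Let $\overline{Q_R}\subset\Omega$, and suppose that $o_j\to o_\infty>0$. For $l\ge1$ let $\mathcal G_l$ be the set of good indices with $2^{-l-1}<w_j\le2^{-l}$. For these indices $J_j\le Cl$, so at most $Cl$ of them satisfy $j<J_j$. For the others, \eqref{decay} gives
\[
c\,o_\infty w_j^\beta\le o_{j-J_j}-o_{j+15}=\sum_{i=j-J_j}^{j+14}(o_i-o_{i+1}).
\]
Each difference $o_i-o_{i+1}$ occurs for at most $Cl$ indices $j\in\mathcal G_l$. Consequently $\sum_{j\in\mathcal G_l}w_j^\beta\le Cl\,o_0/o_\infty$, and
\[
\sum_{j\text{ good}}w_j^{\beta+1}\le C\frac{o_0}{o_\infty}\sum_{l\ge1}l\,2^{-l}<\infty .
\]
This contradicts Lemma~\ref{good}(c).
\end{proof}

\section{Weak solutions and discontinuity}\label{disc}

In this section $m\ge2$, and \eqref{crit} is assumed to fail. Since $\omega\le1$, we can fix $\beta\ge2$ such that
\begin{equation}\label{fail}
\int_0^1\omega(t)^{\beta-1}\,\frac{dt}t<\infty .
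\end{equation}
We write $d=m-1$ and $\delta(t)=t\omega(t)=h(t)/f(t)$. Constants may now depend on $n$, $\beta$ and $f$.

We shall construct a subsolution that stays large along a ray issuing from the origin. The heuristic picture is the following. Where $|y|<h(|x|)$, the cross-section grows so fast that an oblique flux acts as a strong drift towards the ray. Where $|y|>h(|x|)$, the variable $y$ is almost frozen, and the coefficients make long excursions from the ray unlikely. The latter device is in the spirit of Meyers' example~\cite{Mey}. A related loss of continuity occurs for the equations of mixed type in Chen--Safonov~\cite{CS}.

We first replace $\omega^{\beta-1}$ by a more regular function.

\begin{lemma}\label{gamma}
We have $\omega(t)\to0$ as $t\to0$. Moreover, there is a locally Lipschitz function $\gamma:(0,1]\to(0,4]$ such that
\[
\omega^{\beta-1}\le C\gamma,\qquad-\tfrac14\gamma\le\delta\gamma'\le C\gamma\quad\text{a.e.},\qquad\int_0^1\gamma(t)\,\frac{dt}t<\infty .
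\]
\end{lemma}

\begin{proof}
We use the variable $\tau=\log h(t)$, for which $d\tau=dt/\delta$ and $dt/t=\omega\,d\tau$. By \eqref{fail}, $\int\omega^\beta\,d\tau<\infty$. The function $\omega e^{-\tau}=1/(tf(t))$ is nonincreasing, so that $\omega(\sigma)\ge\omega(\tau)/e$ for $\tau-1\le\sigma\le\tau$. It follows that $\omega\to0$ as $\tau\to-\infty$. Define
\[
\gamma(\tau)=\int_{-\infty}^\tau e^{(\sigma-\tau)/4}\omega(\sigma)^{\beta-1}\,d\sigma .
\]
Then $c\,\omega^{\beta-1}\le\gamma\le4$, and $\delta\gamma'=d\gamma/d\tau=\omega^{\beta-1}-\gamma/4$. By H\"older's inequality and Young's inequality for convolutions, $\int\gamma\omega\,d\tau\le4\int\omega^\beta\,d\tau$.
\end{proof}

Put $c_0=4^{-\beta}$, and fix $R\le1$ so small that
\begin{equation}\label{Rsmall}
\omega\le\frac1{4\beta}\ \text{ on }(0,R],\qquad\int_0^R\gamma(t)\,\frac{dt}t\le\frac{c_0}4 .
\end{equation}
In the next proposition we use coordinates $(r,z,y)$ in
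\[
\mathcal O=(0,R)\times\R^d\times(-h(R),h(R)),\qquad\text{with}\quad\nf=(\partial_r,\nabla_z,f(r)\partial_y).
\]

\begin{prop}\label{barrier}
There are a locally Lipschitz function $V$ on $\mathcal O$ and a measurable symmetric matrix field $M$, with $cI\le M\le CI$, such that:
\begin{enumerate}
\item[(i)] $0\le V\le c_0$, and $V(r,0,0)\ge3c_0/4$ for $0<r<R$;
\item[(ii)] in $\{V>0\}$ we have $|z|<r/3$, $|y|\le Cr$ and $|\nf V|\le C/r$;
\item[(iii)] $\int M\nf V\cdot\nf\varphi\le0$ for every nonnegative Lipschitz function $\varphi$ with compact support in $\mathcal O$.
\end{enumerate}
\end{prop}

\begin{proof}
We divide the proof into five steps.

{\it Step 1.} Let $t(y)=h^{-1}(|y|)$, and define on $\mathcal O$
\[
t=\max\{r,t(y)\},\qquad s=t-r,\qquad\rho=(s^2+|z|^2)^{1/2},\qquad\theta=\rho/t,
\]
\[
\Psi=\theta^\beta+\int_t^R\gamma(\sigma)\,\frac{d\sigma}\sigma+\frac{s\,\gamma(t)}t,\qquad G=\frac{\theta^{\beta-1}+\gamma(t)}t,\qquad V=(c_0-\Psi)_+ .
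\]
These functions are locally Lipschitz, and (i) follows from \eqref{Rsmall}. Where $V>0$ we have $\theta<1/4$, and hence $r>3t/4$. This gives $|z|<r/3$ and $|y|\le h(t)\le Cr$.

On the open set $\mathcal O'=\{\theta<1/2\}$ we shall find a vector field $F=(F_r,F_z,F_y)$ such that
\begin{equation}\label{align}
|F|+|\nf\Psi|\le CG,\qquad F\cdot\nf\Psi\ge\tfrac12G^2,
\end{equation}
and such that, for all nonnegative Lipschitz functions $\varphi$ with compact support in $\mathcal O'$,
\begin{equation}\label{super}
\int F\cdot\nf\varphi\ge0 .
\end{equation}
We treat separately $\mathcal O_1=\mathcal O'\cap\{|y|<h(r)\}$ and $\mathcal O_2=\mathcal O'\cap\{|y|>h(r)\}$.

{\it Step 2.} In $\mathcal O_1$ we have $t=r$, $s=0$ and $\theta=|z|/r$. Thus $\Psi$ and $G$ do not depend on $y$, and
\[
\partial_r\Psi=-\frac{\beta\theta^\beta+\gamma}r,\qquad|\nabla_z\Psi|=\frac{\beta\theta^{\beta-1}}r .
\]
With a constant $\kappa\ge1$ to be fixed in Step 4, we set
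\[
F_r=-\kappa G,\qquad F_z=\nabla_z\Psi,\qquad F_y=-\frac{y}{f(r)}E_+,\qquad\text{where }E=\partial_rF_r+\dv_zF_z .
\]
By Young's inequality and Lemma~\ref{gamma},
\[
\delta\dv_zF_z=\beta(\beta+d-2)\frac{\omega\theta^{\beta-2}}r\le C_2G,
\]
where $C_2$ is independent of $\kappa$. Since $G=|z|^{\beta-1}r^{-\beta}+\gamma/r$, Lemma~\ref{gamma} and \eqref{Rsmall} give
\[
-\delta\,\partial_rG\le\Big(\beta\omega+\frac14\Big)G\le\frac G2 .
\]
Therefore
\begin{equation}\label{Eplus}
|F_y|\le\delta E_+\le(\kappa/2+C_2)G .
\end{equation}
Moreover, $F\cdot\nf\Psi\ge(\gamma^2+\theta^{2\beta-2})/r^2\ge G^2/2$. Hence \eqref{align} holds in $\mathcal O_1$.

{\it Step 3.} In $\mathcal O_2$ we have $t=t(y)$. For fixed $y$ we use $(s,z)$ as coordinates in a half-space of $\R^{d+1}$. Let $e_s=-e_r$, let $e_\rho$ be the radial unit vector in these coordinates, and let $\xi=e_\rho\cdot e_s=s/\rho\in[0,1]$. Then
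\[
\nabla_{r,z}\Psi=\frac1t\big(\beta\theta^{\beta-1}e_\rho+\gamma(t)e_s\big).
\]
Differentiation with respect to $t$, for fixed $r$ and $z$, gives
\[
|f(r)\partial_y\Psi|=\frac{f(r)}{f(t)}\Big|\frac{\beta\theta^{\beta-1}(\xi-\theta)}t+\frac{s\gamma'(t)}t-\frac{s\gamma(t)}{t^2}\Big|\le CG .
\]
Here we used $f(r)\le f(t)$, Lemma~\ref{gamma}, and the inequality $sf(r)/f(t)\le h(t)/f(t)=\delta(t)$. We set $F_y=0$ and
\[
(F_r,F_z)=\frac{\theta^{\beta-1}}t\Big(e_\rho+(\beta+d)(2-\xi)(e_s-\xi e_\rho)\Big)+\frac{\gamma(t)}t\,e_s .
\]
The vector $e_s-\xi e_\rho$ is orthogonal to $e_\rho$, and its scalar product with $e_s$ is $1-\xi^2\ge0$. Hence all terms in $F\cdot\nf\Psi$ are nonnegative, and \eqref{align} holds in $\mathcal O_2$.

For fixed $y$ the field $(F_r,F_z)$ is locally Lipschitz up to $s=0$. We have $e_s-\xi e_\rho=\rho\nabla\xi$, $\rho^2|\nabla\xi|^2=1-\xi^2$ and $\rho^2\Delta\xi=-d\xi$. Therefore
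\[
\dv_{r,z}(F_r,F_z)=\frac{\rho^{\beta-2}}{t^\beta}\Big(\beta+d-1-(\beta+d)\big(1-\xi^2+d\,\xi(2-\xi)\big)\Big)\le0 .
\]
The last inequality holds because $d\ge1$, and so
\[
1-\xi^2+d\,\xi(2-\xi)\ge1+2\xi(1-\xi)\ge1 .
\]
At $s=0$ we have $F_r\ge-2(\beta+d)G$.

{\it Step 4.} We prove \eqref{super}. Let $\int_\Gamma$ denote integration over the interface $\{r=t(y)\}$ with respect to $dz\,dy$. In $\mathcal O_2$ we integrate by parts in $(r,z)$ for fixed $y$. By Step 3,
\[
\int_{\mathcal O_2}F\cdot\nf\varphi\ge-2(\beta+d)\int_\Gamma G\varphi .
\]
In $\mathcal O_1$, integration by parts in $(r,z)$ gives
\[
\int_{\mathcal O_1}(F_r\,\partial_r\varphi+F_z\cdot\nabla_z\varphi)=-\int_{\mathcal O_1}E\varphi+\kappa\int_\Gamma G\varphi .
\]
In the remaining term we integrate by parts in $y$ over $(-h(r),h(r))$. In the boundary terms we substitute $y=\pm h(r)$, so that $h(r)\,dr=\delta(r)\,|dy|$. This gives
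\[
\int_{\mathcal O_1}F_y\,f\,\partial_y\varphi=-\int_{\mathcal O_1}yE_+\,\partial_y\varphi=\int_{\mathcal O_1}E_+\varphi-\int_\Gamma\delta E_+\varphi .
\]
Adding the three relations and using \eqref{Eplus}, we arrive at
\[
\int F\cdot\nf\varphi\ge\Big(\frac\kappa2-C_2-2(\beta+d)\Big)\int_\Gamma G\varphi .
\]
The choice $\kappa=2C_2+4(\beta+d)$ proves \eqref{super}.

{\it Step 5.} By \eqref{align} and Lemma~\ref{matrix}, there is a measurable symmetric matrix field $M$ on $\mathcal O'$ with $cI\le M\le CI$ and $M\nf\Psi=F$. We put $M=I$ elsewhere. Since $G\le C/r$ in $\mathcal O'$, the proof of (ii) is complete.

Let $\varphi$ be as in (iii), and use \eqref{super} with $\varphi\min\{V/\varepsilon,1\}$. Since $F\cdot\nf V\le0$, we obtain $\int\min\{V/\varepsilon,1\}F\cdot\nf\varphi\ge0$. Letting $\varepsilon\to0$ proves (iii).
\end{proof}

The barrier applies to a larger family of weights. For $1\le l\le m$ let
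\[
\varrho_l(x)=(x_1^2+\dots+x_l^2)^{1/2}.
\]
The spaces and solutions for the weight $f(\varrho_l(x))$ are defined as in Sections~\ref{prel} and~\ref{sol}.

\begin{theorem}\label{counter}
Let $m\ge2$, $k\ge1$ and $1\le l\le m$, and suppose that \eqref{crit} fails. Then there are a measurable symmetric matrix field $A$, comparable to $\diag(I_m,f(\varrho_l(x))^2I_k)$, and a bounded solution $u$ of $\dv(A\nabla u)=0$ in a neighborhood of the origin, such that no representative of $u$ is continuous at the origin.
\end{theorem}

\begin{proof}
It suffices to treat $k=1$, since variables on which $u$ does not depend can be added. Write $x=(x_1,z)$ and $\Omega=\{|x|<R,\ |y|<h(R)\}$.

On the cone $\mathcal C=\{|z|<x_1\}$, the map $\Xi(x)=(\varrho_l(x),z)$ is a diffeomorphism onto a set containing $\{|z|<r/2\}$. Both $D\Xi$ and its inverse are bounded. Let $V^+(x,y)=V(\Xi(x),y)$ for $x\in\mathcal C$, and let $V^+=0$ elsewhere. For $x\in\mathcal C$ put
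\[
M^+=|\det D\Xi|\,P^{-1}M(\Xi(x),y)P^{-T},\qquad P=\diag(D\Xi,1),
\]
and put $M^+=I$ elsewhere. By Proposition~\ref{barrier} and a change of variables, $V^+$ is a locally Lipschitz subsolution for $M^+$ in $\Omega\setminus\{x=0\}$.

In $\{V^+>0\}$ we have $|y|\le C|x|$ and $|\nf V^+|\le C/|x|$. As $m\ge2$, it follows that $\nf V^+\in L^2(\Omega)$. The functions $\eta_\varepsilon=\min\{1,(|x|/\varepsilon-1)_+\}$ satisfy
\[
\int_{\{V^+>0\}}|\nf\eta_\varepsilon|^2\le C\varepsilon^{m-1}\to0\qquad\text{as }\varepsilon\to0 .
\]
Hence $\eta_\varepsilon V^+\to V^+$ in $H_f(\Omega)$. Testing with $\eta_\varepsilon\varphi$ shows that $V^+$ is a subsolution in all of $\Omega$.

Let $V^-$ and $M^-$ be obtained from $V^+$ and $M^+$ by the reflection $x_1\mapsto-x_1$. The sets $\{V^+>0\}$ and $\{V^->0\}$ are disjoint. We use the matrix $M^\pm$ in $\{V^\pm>0\}$ and the identity elsewhere, and multiply it by a constant so that \eqref{ell} holds. Both $V^+$ and $V^-$ are subsolutions for this matrix, and $V^+\le c_0-V^-$.

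By the Lax--Milgram theorem there is a solution $u$ with $u-V^+\in H_{f,0}(\Omega)$. The functions $(V^+-u)_+$ and $(u-c_0+V^-)_+$ belong to $H_{f,0}(\Omega)$. Using them as test functions, we obtain
\[
0\le V^+\le u\le c_0-V^-\le c_0 .
\]
For $0<r<R$, the function $V^\pm$ is continuous and at least $3c_0/4$ at the point $(\pm r,0,0)$. Thus the essential oscillation of $u$ is at least $c_0/2$ in every neighborhood of the origin.
\end{proof}

Theorems~\ref{plane} and~\ref{suff}, together with Theorem~\ref{counter} for $l=m$, give the characterization announced in the introduction.

\begin{theorem}[Continuity criterion]\label{main}
Let $f:(0,\infty)\to(0,\infty)$ be nondecreasing and let $m,k\ge1$. The following are equivalent.
\begin{enumerate}
\item[(a)] Every solution of every equation \eqref{eq} is continuous.
\item[(b)] Every bounded solution of every equation \eqref{eq} with a symmetric matrix is continuous.
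\item[(c)] Either $m=1$, or $\int_0^1\omega(t)^\beta\,dt/t=\infty$ for every $\beta>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
In the following examples $f$ is prescribed near $0$, where $\omega$ is comparable to $f/(tf')$. For $f(t)=t^{(\log\log(1/t))^\sigma}$, condition \eqref{crit} holds for every $\sigma>0$. It fails for $f(t)=t^{(\log(1/t))^\sigma}$ and for $f(t)=e^{-t^{-\sigma}}$, for every $\sigma>0$. In particular, Theorem~\ref{counter} with $l=k=1$ gives, in each dimension $n\ge3$, a bounded discontinuous solution with a symmetric matrix comparable to $\diag(I_{n-1},e^{-2|x_1|^{-\sigma}})$. This includes the range $0<\sigma<1$, in which all solutions are locally bounded by \cite{KRSS} and the smooth model operator is hypoelliptic by \cite{KS}.
\end{remark}

\end{document}
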